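# Polynomial mixing for loop excitations of the 4D toric code and 3D Ising gauge theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The thermal excitations of the four-dimensional toric code, and of Ising lattice gauge theory in three dimensions, are closed loops. Local dynamics moves them one plaquette at a time. At low temperature a large loop should shrink under its line tension, so the excitations should equilibrate in polynomial time from any initial state. Earlier rapid mixing results start from a ground state or use nonlocal updates. We prove that the local chain mixes in polynomial time from every initial state, on the torus of any dimension, throughout the low-temperature phase.

We build on the recent proof by Ganguly and Gheissari of polynomial mixing for the planar Ising model with plus boundary. In that proof, small excitations are controlled by a weak Poincaré inequality and an interface is updated in windows of logarithmic size. Their route to worst-case mixing uses monotonicity, which loops in dimension three and higher lack. We replace it by showing that every family of long loops can be cut into boundedly many pieces, slid rigidly, and rejoined with smaller total line tension.

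## 1. Introduction

Let $\mathbb T=(\mathbb Z/L\mathbb Z)^d$ with $d\ge2$ and $L\ge3$, and add sets of edges modulo two. Let $\Omega$ be the set of all sums of plaquette boundaries $\partial p$. At inverse temperature $\beta$, the loop model is
$$\pi(F)=Z^{-1}z^{|F|},\qquad F\in\Omega,\qquad z=e^{-2\beta}.$$

For $d=2$ this is the law of the Ising contours. For $d=3$ it is the law of the frustrated plaquettes in Wegner's $\mathbb Z_2$ gauge theory [W], drawn on the dual lattice. For $d=4$, two independent copies give the thermal law of the syndrome (the set of violated checks) of the toric code [DKLP].

The weights are those of the high-temperature expansion of the Ising model on $\mathbb T$ with coupling $\operatorname{artanh}z$. If $K_c(d)$ is the critical Ising coupling on $\mathbb Z^d$, the low-temperature phase is therefore
$$\beta>\beta_c(d):=-\tfrac12\log\tanh K_c(d).$$
For $d=3$ this is the deconfined phase of the gauge theory.

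The Glauber dynamics jumps from $F$ to $F+\partial p$ at rate $c(F,p)$. We assume detailed balance, and that the rates are bounded above and below by positive constants independent of $L$. The heat-bath and Metropolis rates qualify. The mixing time is
$$t_{\rm mix}=\inf\Big\{t:\max_{F\in\Omega}\|\mathbb P_F(F_t\in\cdot)-\pi\|_{\rm TV}\le\tfrac14\Big\}.$$

Dennis, Kitaev, Landahl and Preskill [DKLP] proposed local moves of this kind as a recovery procedure for the 4D code. Alicki, Horodecki, Horodecki and Horodecki [AHHH] proved that encoded information survives for an exponential time at large $\beta$. So the full quantum system mixes slowly, and the question is whether the encoded information is its only slow feature.

Two recent results address parts of this question. Bergamaschi, Gheissari and Liu [BGL] proved rapid convergence within a logical sector at large $\beta$, for a quasi-local dynamics started from a ground state. Hangleiter, Ju and Vazirani [HJV] sampled the Gibbs state with global cluster updates. Neither result covers the local chain started with macroscopic loops, for which we know of no subexponential bound when $d\ge3$.

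Even in the plane, the disappearance of a large droplet was long known only in quasi-polynomial time [LMST]. Ganguly and Gheissari [GG] have now proved a polynomial bound. Our main result gives such a bound for loops in every dimension.

**Theorem 1.1.** *Let $d\ge2$ and $\beta>\beta_c(d)$. There is a constant $C$, independent of $L$, such that the Glauber dynamics on $\Omega$ has $t_{\rm mix}\le L^C$.*

**Corollary 1.2.** *The following hold in total variation within $\varepsilon\in(0,1/2)$, at all times $t\ge L^C\log(1/\varepsilon)$ and from every initial state.*

1. *For $\beta>\beta_c(4)$, under the Davies dynamics of the 4D toric code with single-qubit $X$ and $Z$ couplings and positive rates, the syndrome has its thermal law.*
2. *For $\beta>\beta_c(3)$, under the single-link heat-bath dynamics of $\mathbb Z_2$ gauge theory on the three-dimensional torus, the plaquette variables have their equilibrium joint law. Hence so do all contractible Wilson loops.*

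We do not optimize $C$. We make no claim for $\beta\le\beta_c(d)$, or for domains with boundary.

### 1.1 Challenges and ideas

Both statements follow from a Poincaré inequality. Put
$$\mathcal E(f)=\sum_p\sum_{F\in\Omega}\pi(F)\big(f(F+\partial p)-f(F)\big)^2 .$$

**Theorem 1.3.** *Let $d\ge2$ and $\beta>\beta_c(d)$. There is $C$ such that $\operatorname{Var}_\pi(f)\le L^C\mathcal E(f)$ for every $f:\Omega\to\mathbb R$.*

The key idea of [GG] is that a *weak* Poincaré inequality, with a polynomially small error, is enough. Such an inequality lets one discard excitations larger than $C\log L$, and anything inside a window of that size costs only a polynomial. The error is harmless because the system can be built one vertex at a time. The censoring inequality [PW] turns that construction into a worst-case bound.

Censoring needs a monotone system, and it also reduces the planar problem to a single interface. For $d\ge3$ a loop has no inside, and we have no such order. We must therefore treat arbitrary tangles of long loops. Some of these have essentially no curvature to drive them, such as two parallel winding loops or one nearly straight loop that winds twice.

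We make two changes. First, we prove a weak inequality whose error is measured in $L^2$, uniformly over all frozen loops, so that the error can be absorbed without censoring. Second, in place of the multiscale resampling of [GG], we translate long arcs rigidly. This preserves their weight, however irregular they are.

## 2. Proof sketch

### 2.1 Mixing off the long loops

Call a loop long if its length exceeds a large multiple $s$ of $\log L$, and let $\Gamma$ be the union of the long loops. Normalize $f$ so that $\pi(f\mid\Gamma=\varnothing)=0$. As in [GG], we split
$$\pi(f^2)=\pi\big[\operatorname{Var}(f\mid\Gamma)\big]+\sum_{\Gamma\ne\varnothing}\bar\pi(\Gamma)\,\pi(f\mid\Gamma)^2,\tag{2.1}$$
where $\bar\pi$ is the law of $\Gamma$. We bound each term by $L^C\mathcal E(f)+o(1)\pi(f^2)$.

Freeze an arbitrary part of the configuration and average $f$ over the short loops elsewhere. Our weak Poincaré inequality compares two such averages when the frozen parts differ in one logarithmic window. Revealing the short loops one vertex at a time then bounds the first term of (2.1).

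### 2.2 Mixing of the long loops

A *surgery* removes boundedly many paths of logarithmic length from $\Gamma$, translates some of the remaining pieces, and joins the loose ends. If the pieces stay apart, translation barely changes their weight. If the new joins have less line tension than the removed paths, by a large multiple of $\log L$, the gain in weight beats the polynomial number of ways to describe the surgery.

We show that every $\Gamma\ne\varnothing$ reaches such a surgery through polynomially many local changes.

- Crumpled paths and near contacts can be shortened on the spot.
- If a loop points in two different directions, we slide the arc between those two places.
- Otherwise the loop winds around the torus. We translate it, or permute its pieces, until it nearly touches another strand.

### 2.3 Reducing the main results to the Poincaré inequality

*Proof of Theorem 1.1 and Corollary 1.2.* The Dirichlet form of the chain is at least a constant times $\mathcal E$, so Theorem 1.3 gives a polynomial relaxation time. Since $\log(1/\min\pi)\le CL^d$, the mixing time is polynomial [LP, Chapter 20].

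In the gauge theory, flipping a link changes the four plaquettes around it. Their dual edges bound a dual plaquette, and the rate depends only on the plaquette variables. These variables therefore follow our chain with $d=3$.

The toric code has qubits on plaquettes and Hamiltonian
$$-\sum_{\text{edges }e}\ \prod_{p\supset e}X_p\ -\sum_{\text{cubes }c}\ \prod_{p\subset c}Z_p .$$
The operator $Z_p$ flips the four edge checks on $\partial p$. The operator $X_p$ flips four cube checks, which bound a dual plaquette. The Davies rates depend only on the energy change and satisfy detailed balance. On functions of the checks, the generator thus acts as two independent copies of our chain with $d=4$.

In both cases the claim follows from submultiplicativity of the distance to equilibrium. ∎

### 2.4 Outline of paper

Section 3 states the equilibrium inputs, which are proved in Appendix A. Section 4 proves the weak Poincaré inequality. Section 5 treats surgeries, and Section 6 proves Theorem 1.3.

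### 2.5 Acknowledgments

Besides the strategy of [GG], we use several classical devices. The vertex splitting is in the spirit of Fisher [F]. Lemma 3.3 adapts random-line estimates as in [PV], and Lemma 3.4 uses an elementary form of the switching lemma [A]. Lemma 4.1 uses the cycle unwinding of Jerrum and Sinclair [JS]. Corollary 4.4 is a martingale decomposition in the style of Lu and Yau [LY].

## 3. Low-temperature representation and loops

Fix $d$ and $\beta>\beta_c(d)$, and let $L$ be large. Constants $c,C>0$ depend only on $d$ and $\beta$. They do not depend on the scales chosen in Section 3.3.

### 3.1 Loop decomposition

Replace each vertex of $\mathbb T$ by a path on $2d$ new vertices, and attach each incident edge to a different one, in the same way at every vertex. The resulting graph $\widehat{\mathbb T}$ has maximum degree three, and translations act on it.

For a set $X$ of its edges, let $V(X)$ be the set of incident vertices and $\partial X$ the set of vertices of odd degree. Let $|X|$ count only the original edges in $X$. Call $X$ *even* if $\partial X=\varnothing$.

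Every even edge set of $\mathbb T$ extends uniquely to an even edge set of $\widehat{\mathbb T}$, and we identify the two. Since degrees are at most three, an even set is a vertex-disjoint union of simple cycles, called *loops*. Paths are simple, and $\operatorname{len}$ counts all edges of a path or loop.

A *box* is the subgraph of $\widehat{\mathbb T}$ induced by an $\ell^\infty$-ball of radius less than $L/4$. Every even subset of a box belongs to $\Omega$.

### 3.2 Random line representation

For a subgraph $H\subset\widehat{\mathbb T}$ and a vertex set $A$, put
$$Z_H(A)=\sum_{X\subset H,\ \partial X=A}z^{|X|},\qquad Z_H=Z_H(\varnothing),\qquad G_H(x,y)=\frac{Z_H(\{x\}+\{y\})}{Z_H}.$$
Then $Z_H(A)/Z_H$ is a spin correlation of the ferromagnetic Ising model on $H$, with coupling $\operatorname{artanh}z$ on original edges and infinite coupling on new ones. The assumption on $\beta$ enters through the following result.

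**Theorem 3.1** ([ABF], [CIV]). *Let $G$ be the Ising two-point function on $\mathbb Z^d$ at a coupling in $(0,K_c(d))$. There is a norm $\xi$ on $\mathbb R^d$, with strictly convex unit ball, such that $G(0,x)=e^{-\xi(x)+o(|x|)}$ and $G(0,x)\le e^{-\xi(x)}$.*

Put $\tau=\xi(e_1)$ and $\|\cdot\|=\xi/\tau$. By lattice symmetry, $\|x\|_\infty\le\|x\|\le\|x\|_1$. By strict convexity and compactness, there is $\kappa>0$ such that
$$\|u+u'\|\le2-\kappa\qquad\text{whenever }\|u\|=\|u'\|=1\text{ and }\|u-u'\|\ge\tfrac12.\tag{3.1}$$

Distances and balls in $\widehat{\mathbb T}$ refer to the $\|\cdot\|$-distance between the underlying points of the torus. The *displacement* of an oriented path is the sum of its steps in $\mathbb Z^d$. For each pair $x,y$, fix a path $p(x,y)$ between them that projects to an $\ell^1$-geodesic.

**Lemma 3.2.**

1. *$G_H(x,y)$ is increasing in $H$, and $G_H(x,y)\,Z_H(A+\{x\}+\{y\})\le Z_H(A)$.*
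2. *Always $G_H(x,y)\le Ce^{-c\operatorname{dist}(x,y)}$. If $H$ lies in a box, then $G_H(x,y)\le e^{-\tau\operatorname{dist}(x,y)}$.*
3. *If $\operatorname{dist}(x,y)\le n$ and $Q$ is a box of radius at least $2n$ centered at $x$, then $G_Q(x,y)\ge e^{-\tau\operatorname{dist}(x,y)-o(n)}$, uniformly as $n\to\infty$.*

Write $H-\eta$ for $H$ with the vertices of $\eta$ deleted.

**Lemma 3.3.** *For every $H$, with sums over paths $\eta\subset H$,*
$$\sum_{\eta:x\to y,\ \operatorname{len}\eta\le L/5}z^{|\eta|}Z_{H-\eta}\le e^{-\tau\operatorname{dist}(x,y)}Z_H,\qquad\sum_{\eta\text{ from }x,\ \operatorname{len}\eta\ge n}z^{|\eta|}Z_{H-\eta}\le Ce^{-cn}Z_H .$$

Fix $c_0\in(0,1/2]$ with $2\tau c_0$ at most this constant $c$. For a path from $x$ to $y$, define
$$\operatorname{cost}(\eta)=\max\{\operatorname{dist}(x,y),\ 2c_0\operatorname{len}\eta\}.$$
Paths with prescribed ends and a prescribed length at most $L/5$ share one cost, and they satisfy
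$$\sum_\eta z^{|\eta|}Z_{H-\eta}\le Ce^{-\tau\operatorname{cost}}Z_H.\tag{3.2}$$

For a vertex set $U$, let $Z^U=Z_{\widehat{\mathbb T}-U}$. Let $\nu_U(B)=z^{|B|}/Z^U$ be the corresponding law on *all* even sets $B$ that avoid $U$.

**Lemma 3.4.**

1. *Let $B\sim\nu_U$ and $B'\sim\nu_{U'}$ be independent. The probability that $B+B'$ contains a path avoiding $U\cup U'$, with ends at distance at least $n$, is at most $L^Ce^{-cn}$.*
2. *If $\operatorname{dist}(U,V)\ge n\ge C\log L$, then $Z^{U\cup V}Z^\varnothing=(1+O(L^Ce^{-cn}))\,Z^UZ^V$.*

### 3.3 Long and short loops

We use five integer scales
$$k\ll m\ll r\ll\ell\ll s.$$
Here $k$ is a large constant multiple of $\lceil\log L\rceil$, and each later scale is a sufficiently large constant multiple of the one before.

A loop is *short* if its length is at most $s$, and *long* otherwise. An even set is short if all its loops are. Short sets belong to $\Omega$. Hence, for $F\in\Omega$, the union $\Gamma$ of its long loops also belongs to $\Omega$.

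Deleting one edge from a long loop and applying Lemma 3.3 gives, for every $U$,
$$\nu_U(B\text{ is not short})\le L^Ce^{-cs}\le\tfrac14.\tag{3.3}$$

## 4. Mixing off the long loops

Fix $f:\Omega\to\mathbb R$. Let $Q_o$ be the box of radius $10s$ about $o\in\mathbb T$, and let $f_o$ be the conditional expectation of $f$ under $\pi$ given the edges outside $Q_o$. Put
$$\mathcal D=\sum_o(f-f_o)^2 .$$
If $F,F'\in\Omega$ differ only inside a ball of radius $10s$, then $f_o(F)=f_o(F')$ for some $o$. In that case
$$(f(F)-f(F'))^2\le2\mathcal D(F)+2\mathcal D(F').\tag{4.1}$$

The next lemma replaces the cut-width bound used in [GG], which would give only $e^{Cs^{d-1}}$.

**Lemma 4.1.** *$\pi(\mathcal D)\le e^{Cs}\mathcal E(f)$.*

*Proof.* We work on $\mathbb T$. Let $W$ be the edge set, modulo two, of a closed walk of length $n<L$. Sort its steps by direction, using at most $n^2$ adjacent transpositions. Each transposition changes the edge set by a plaquette boundary or not at all, and the sorted walk has empty edge set. Every intermediate set has at most $n$ edges. By Cauchy–Schwarz,
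$$\sum_F\pi(F)(f(F+W)-f(F))^2\le n^4z^{-n}\mathcal E(f).\tag{4.2}$$

Now let $\nu$ be $\pi$ conditioned on the edges outside $Q_o$, and let $F,F'$ be independent samples of $\nu$. Then $X=F+F'$ is an even subset of $Q_o$. For each such $X$, fix a decomposition into cycles and list its edges cycle by cycle, in cyclic order.

Let $X_j$ consist of the first $j$ edges, with $X_j=X$ for $j\ge|X|$. It has at most two odd vertices. Join them by a geodesic to obtain an even set $Y_j\subset Q_o$. Then $Y_j+Y_{j+1}$ is the edge set of a closed walk of length at most $Cs$.

The map $(F,F')\mapsto(F+Y_j,F'+Y_j)$ is an involution, because $Y_j$ depends only on $X$. Adding $X_j$ to both configurations preserves $|F|+|F'|$, and the geodesic changes this sum by at most $Cs$. So the law of $F+Y_j$ is at most $e^{Cs}\nu$. Telescoping along $j$ gives
$$\operatorname{Var}_\nu(f)\le e^{Cs}\sum_W\sum_F\nu(F)(f(F+W)-f(F))^2,$$
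where $W$ ranges over the at most $e^{Cs}$ closed walks of length at most $Cs$ in $Q_o$. Average over the conditioning, apply (4.2), and sum over $o$. ∎

**Definition 4.2.** An *environment* is a pair $(\Lambda,U)$, where $\Lambda\in\Omega$ and $U$ is any vertex set. Its average is
$$\langle\varphi\rangle_{\Lambda,U}=\nu_U\big[\varphi(\Lambda+B)\mid B\text{ short}\big].$$
Two environments are *close* if $\Lambda+\Lambda'$ and $U\triangle U'$ lie in a common ball of radius $s$.

For example, $\pi(\varphi\mid\Gamma)=\langle\varphi\rangle_{\Gamma,V(\Gamma)}$.

**Lemma 4.3** (weak Poincaré inequality). *For a suitable $c>0$, put $\Psi=\mathcal D+e^{-cs}f^2$. If $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ are the averages of two close environments, then*
$$\big(\langle f\rangle-\langle f\rangle'\big)^2\le L^C\big(\langle\Psi\rangle+\langle\Psi\rangle'\big).$$

*Proof.* Let $B\sim\nu_U$ and $B'\sim\nu_{U'}$ be independent, and put $X=B+B'$. This set avoids $U\cap U'$. List the loops of $X$ that avoid $U\cup U'$ in a fixed order, and let $Y_j$ be the union of the first $j$ of them. Let $j$ run up to $n=2dL^d$, keeping $Y_j$ constant once the list ends.

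Adding $Y_j$ to both $B$ and $B'$ is a measure-preserving involution. Thus $B_j=B+Y_j$ has law $\nu_U$.

Let $\mathcal G$ be the event that $B'$ and all the $B_j$ are short, and that every loop of $X$ has diameter at most $6s$. A loop of larger diameter contains a path that avoids the ball of Definition 4.2 and has ends at distance at least $s$. Such a path avoids $U\cup U'$. By Lemma 3.4 and (3.3),
$$\mathbb P(\mathcal G^c)\le L^Ce^{-cs}.$$

On $\mathcal G$, consider the sequence
$$\Lambda+B_0,\ \Lambda+B_1,\ \dots,\ \Lambda+B_n,\ \Lambda'+B'.$$
Consecutive terms differ inside a ball of radius $10s$. For the last pair this holds because $B_n+B'$ consists of loops that meet $U\triangle U'$. Write $\Delta=f(\Lambda+B)-f(\Lambda'+B')$. By (4.1),
$$\mathbb E[\Delta^2\mathbf 1_{\mathcal G}]\le L^C\big(\langle\mathcal D\rangle+\langle\mathcal D\rangle'\big).$$

Let $\mathcal S\supset\mathcal G$ be the event that $B$ and $B'$ are short. By Cauchy–Schwarz,
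$$\mathbb E[\Delta\mathbf 1_{\mathcal S\setminus\mathcal G}]^2\le2\,\mathbb P(\mathcal G^c)\big(\langle f^2\rangle+\langle f^2\rangle'\big).$$
The lemma follows, since $\langle f\rangle-\langle f\rangle'=\mathbb E[\Delta\mid\mathcal S]$ and $\mathbb P(\mathcal S)\ge1/2$. ∎

**Corollary 4.4.** *$\pi[\operatorname{Var}(f\mid\Gamma)]\le L^C\pi(\Psi)$.*

*Proof.* Enumerate the vertices of $\widehat{\mathbb T}$. Let $\mathcal F_i$ reveal $\Gamma$ and, for each of the first $i$ vertices, the loop through it or the absence of one.

Given $\mathcal F_i$, the law of $F$ is that of an environment. Here $\Lambda$ is the union of the revealed loops, and $U$ is $V(\Lambda)$ together with the first $i$ vertices. Consecutive environments are close. By Lemma 4.3 and the tower property,
$$\pi\big[(\pi(f\mid\mathcal F_{i+1})-\pi(f\mid\mathcal F_i))^2\big]\le2L^C\pi(\Psi).$$
The martingale increments are orthogonal, so summing over $i$ proves the claim. ∎

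## 5. Mixing of the long loops

### 5.1 Surgeries

Put $n_0=\lceil10/c_0\rceil$ and $J=10n_0(d+5)$. These constants do not depend on the scales.

**Definition 5.1.** Let $\Gamma\in\Omega$ consist of long loops. A *surgery* $S$ of $\Gamma$ has three parts.

1. Remove the edges of at most $J$ edge-disjoint paths in $\Gamma$, called *windows*, each of length between $3$ and $\ell$. Call the remaining edge set $\Gamma^\circ$.
2. Translate each component of $\Gamma^\circ$, moving at most $J$ of them. Components with different translation vectors must be at distance at least $k$, both before and after. Call the result $\Lambda^\circ$.
3. Choose at most $J$ pairs $(x_i,y_i)$, called *joins*, with $\operatorname{dist}(x_i,y_i)\le\ell$. Their sum $P=\sum_ip(x_i,y_i)$ must satisfy $\Lambda^\circ+P\in\Omega$.

The environment of $S$ is $(\Lambda^\circ+P,V(\Lambda^\circ))$, with average $\langle\cdot\rangle_S$. Its *gain* is
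$$\operatorname{gain}(S)=\sum_{\text{windows }\eta}\operatorname{cost}(\eta)-\sum_i\operatorname{dist}(x_i,y_i).$$
The trivial surgery does nothing, and its average is $\pi(\cdot\mid\Gamma)$.

This section proves the following two propositions.

**Proposition 5.2.** *For every $\varphi\ge0$,*
$$\sum_{\Gamma,S}\bar\pi(\Gamma)\langle\varphi\rangle_S\le e^{C\ell}\pi(\varphi).\tag{5.1}$$
*Moreover,*
$$\sum_{\Gamma,S:\ \operatorname{gain}(S)\ge k}\bar\pi(\Gamma)\langle f^2\rangle_S\le L^Ce^{-\tau k/2}\pi(f^2)+e^{C\ell}\pi(\mathcal D).\tag{5.2}$$

**Proposition 5.3.** *Every $\Gamma\ne\varnothing$ has surgeries $S_0,\dots,S_n$, with $n\le L^C$, such that $S_0$ is trivial, consecutive environments are close, and $\operatorname{gain}(S_n)\ge k$.*

### 5.2 The weight of a surgery

For a sum $P$ of at most $J$ joins, define the finite measure
$$\pi^P(F)=Z^{-1}z^{|F+P|},\qquad F\in\Omega .$$
Since $|P|\le C\ell$, we have $\pi^P\le e^{C\ell}\pi$. The next lemma replaces this crude factor by the line tension of the joins.

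**Lemma 5.4.** *If $P=\sum_ip(x_i,y_i)$, then*
$$\pi^P(f^2)\le\exp\Big(\tau\sum_i\operatorname{dist}(x_i,y_i)+o(\ell)\Big)\pi(f^2)+e^{C\ell}\pi(\mathcal D).$$

*Proof.* Write $P=P'+p(x,y)$, and let $Q=Q_o$ be centered at $x$. Fix $F$ outside $Q$. Then $(F+P')\cap Q$ ranges over all subsets of $Q$ with some fixed boundary $A$. Likewise $(F+P)\cap Q$ ranges over those with boundary $A+\{x\}+\{y\}$. Outside $Q$ the two sets agree.

The function $f_o$ is constant on this class of configurations. So Lemma 3.2(1) gives
$$\pi^P(f_o^2)\le G_Q(x,y)^{-1}\pi^{P'}(f_o^2).$$
Under both $\pi^P$ and $\pi^{P'}$, the integral of $(f-f_o)^2$ is at most $e^{C\ell}\pi(\mathcal D)$. With Lemma 3.2(3), we obtain
$$\pi^P(f^2)\le4e^{\tau\operatorname{dist}(x,y)+o(\ell)}\pi^{P'}(f^2)+e^{C\ell}\pi(\mathcal D).$$
Iterate at most $J$ times. ∎

*Proof of Proposition 5.2.* The *type* of a surgery records the ends and lengths of its windows, its joins, and one vertex and the translation vector of each moved component. There are at most $L^C$ types. A type determines $P$ and the total cost $h$ of the windows. We claim that, for each type,
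$$\sum_{(\Gamma,S)\text{ of this type}}\bar\pi(\Gamma)\langle\varphi\rangle_S\le Ce^{-\tau h}\pi^P(\varphi).\tag{5.3}$$

Fix $\Gamma^\circ$. Together with the type, it determines the environment. We have $\bar\pi(\Gamma)\le z^{|\Gamma|}Z^{V(\Gamma)}/Z$. The interiors of the windows are vertex-disjoint from one another and from $\Gamma^\circ$. Sum over these interiors one at a time using (3.2). The end edges contribute only a constant factor, so
$$\sum_{\text{windows}}\bar\pi(\Gamma)\le Ce^{-\tau h}z^{|\Gamma^\circ|}Z^{V(\Gamma^\circ)}/Z .$$

Group the components of $\Gamma^\circ$ by translation vector. There are at most $J+1$ groups, at mutual distance at least $k$ before and after translation. Lemma 3.4(2) and translation invariance give $Z^{V(\Gamma^\circ)}\le2Z^{V(\Lambda^\circ)}$. By (3.3), short sets carry at least half of $Z^{V(\Lambda^\circ)}$. Hence the left side of (5.3) is at most
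$$\frac{Ce^{-\tau h}}Z\sum_{\Gamma^\circ}\ \sum_{B\text{ short, avoiding }V(\Lambda^\circ)}z^{|\Lambda^\circ|+|B|}\,\varphi(\Lambda^\circ+B+P).$$

The components of $\Lambda^\circ$ are paths and long loops. So $B$ is exactly the union of the short loops of $\Lambda^\circ+B$, and the type then recovers $\Gamma^\circ$ from $\Lambda^\circ$. Each $F=\Lambda^\circ+B+P\in\Omega$ therefore occurs at most once, with weight $z^{|F+P|}$. This proves (5.3).

Summing (5.3) over types gives (5.1). For (5.2), apply Lemma 5.4 first. Its error $o(\ell)$ is eventually less than $\tau k/2$, because $\ell/k$ is constant. ∎

### 5.3 Finding a surgery with positive gain

We need one consequence of strict convexity. Among any three vectors of norm at least $r$, some two, $a$ and $b$, satisfy
$$\|a-b\|\le\|a\|+\|b\|-\kappa r.\tag{5.4}$$
Indeed, their unit directions obey $2u_1=(u_1+u_2)+(u_1+u_3)-(u_2+u_3)$. So $\|u_i+u_j\|\ge1/2$ for some pair, and (3.1) gives $\|u_i-u_j\|\le2-\kappa$. The triangle inequality then yields (5.4).

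*Proof of Proposition 5.3.* In each step below, the even set $\Lambda^\circ+P$ and the vertex set $V(\Lambda^\circ)$ change only inside one ball of radius $C\ell\le s$. Hence consecutive environments are close, and membership in $\Omega$ is preserved.

**Case 1: a crumpled path.** Suppose $\Gamma$ contains a path of length $n\in[m,\ell]$ whose ends are at distance less than $c_0n$. Remove it and join its ends. The gain is at least $c_0m\ge k$.

From now on, assume that
$$\text{every path in $\Gamma$ of length $n\in[m,\ell]$ has ends at distance at least $c_0n$.}\tag{5.5}$$

**Case 2: a near contact.** Suppose that $x,y\in V(\Gamma)$ satisfy $\operatorname{dist}(x,y)<m$, and that they lie on different loops or are more than $\ell$ steps apart along one loop.

Follow $\Gamma$ for $\lceil r/c_0\rceil$ steps in both directions from $x$, and in one direction from $y$. These three *arms* are edge-disjoint, and by (5.5) their displacements have norm at least $r$. Remove two arms that satisfy (5.4). Join their starting points to each other, and their far ends to each other. The gain is at least $\kappa r-2m\ge k$.

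If neither case occurs, then
$$\text{vertices on different loops, or at least $m$ steps apart on one loop, are at distance at least $c_0m$.}\tag{5.6}$$
Choose a loop $\gamma$ of $\Gamma$. Cut it into consecutive paths $\gamma_1,\dots,\gamma_N$, called *blocks*, with lengths in $[m,2m]$. Their displacements satisfy $c_0m\le\|w_i\|\le2m$. Put $u_i=w_i/\|w_i\|$.

**Case 3: two directions.** Suppose $\|u_j-u_1\|\ge1/2$ for some $j$. Put $t=c_0m/8$, and let $v$ be a lattice vector within distance $d$ of $t(u_j-u_1)$. Then $\|v\|\le c_0m/2$.

Write $a_i,b_i$ for the start and end of $\gamma_i$. For $i=2,\dots,j$ in turn, use the following surgery of $\Gamma$:

- remove $\gamma_1$ and $\gamma_i$;
- translate the possibly empty arc $\gamma_2\cdots\gamma_{i-1}$ by $v$;
- use the joins $(a_1,b_1+v)$ and $(a_i+v,b_i)$.

By (5.6), the moved arc is at distance at least $c_0m/2\ge k$ from the other components, before and after. Since $\|w_1\|\ge2t$, (3.1) gives
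$$\|w_1+v\|\le\|w_1-2tu_1\|+t\|u_1+u_j\|+d\le\|w_1\|-\kappa t+d .$$
Similarly, $\|w_j-v\|\le\|w_j\|-\kappa t+d$. The last surgery thus has gain at least $2\kappa t-2d\ge k$.

**Case 4: a directed loop.** Suppose $\|u_i-u_1\|<1/2$ for all $i$. Let $\lambda$ be a linear functional of norm one with $\lambda(u_1)=1$. Then
$$\lambda(w_i)\ge c_0m/2\quad\text{for all }i.\tag{5.7}$$
Hence $\sum_iw_i=L\omega$ for a nonzero $\omega\in\mathbb Z^d$, and $N\ge L/(2m)$.

An *arrangement* is a cyclic ordering of the blocks together with a translation of each, such that every translated block ends within distance $1$ of the start of the next. A junction is a *break* unless its two blocks are consecutive in $\gamma$, in that order, and have the same translation vector.

An arrangement *collides* if some translated block is within distance $10dm$ of another loop of $\Gamma$, or of a translated block at least $\sqrt L$ positions away in the cyclic order.

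*Step 1: reaching a collision.* We construct at most $L^C$ arrangements that lead from $\gamma$ to a colliding one. Each has at most $d+4$ breaks. Each step moves at most two neighboring blocks, by at most $2m$.

First suppose $\omega\notin2\mathbb Z^d$. The total winding of an element of $\Omega$ is even in every coordinate, so $\Gamma$ has another loop. Translate $\gamma$ by a unit vector by moving $\gamma_1,\dots,\gamma_N$ one at a time. This creates at most two breaks. After at most $dL$ such translations, $\gamma$ reaches the other loop.

Now suppose $\omega\in2\mathbb Z^d$. The Hobby–Rice theorem [HR] states that, for every integrable $g:[0,N]\to\mathbb R^d$, some function $\epsilon:[0,N]\to\{\pm1\}$ with at most $d$ sign changes satisfies $\int\epsilon g=0$. Apply it with $g=w_i$ on $[i-1,i)$, and round the sign changes to integers. This gives a set $I\subset\{1,\dots,N\}$, whose indicator changes at most $d$ times, with
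$$\Big\|\sum_{i\in I}w_i-\frac{L\omega}2\Big\|\le2dm .$$

Bring the blocks of $I$ to the front in increasing order, one at a time, by adjacent transpositions. When neighboring blocks $\gamma_i,\gamma_j$ are exchanged, translate the first by $w_j$ and the second by $-w_i$. At any time, an original junction can be broken only in these places:

- at one of the $d$ changes of the indicator;
- on either side of the moving block;
- where the moving block is currently inserted;
- between $\gamma_N$ and $\gamma_1$.

So there are at most $d+4$ breaks.

At the end, the blocks in $I$ and those outside $I$ form two consecutive groups. Their starting points are within distance $2dm$, because $L\omega/2\in L\mathbb Z^d$. Each group has displacement of norm at least $L-2dm$, so each has more than $\sqrt L$ blocks. This arrangement collides.

In either situation, stop at the first colliding arrangement.

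*Step 2: arrangements give surgeries.* Take as windows the $n_0$ blocks on each side of each break, and translate all other blocks by their vectors. For each window, join the two ends of its translated copy. At each break, join the two ends that meet there. Every component of $\Gamma^\circ$ has a single translation vector, and the initial arrangement gives the trivial surgery.

We check the separation required in Definition 5.1. Before translation it follows from (5.6). After translation there is nothing to check for the initial arrangement.

Every later arrangement follows one that does not collide. Its blocks are therefore at distance at least $10dm-4m\ge k$ from the other loops, and from blocks at least $2\sqrt L$ positions away.

It remains to consider two retained blocks with different vectors that are fewer than $2\sqrt L$ positions apart. There is a break between them, and hence at least $2n_0$ blocks. By (5.7), the displacement between any two of their vertices has norm at least
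$$n_0c_0m-4m-(d+4)\ge k .$$
This norm is also at most $Cm\sqrt L<L/4$, so it equals their distance on the torus. The separation holds.

*Step 3: using the collision.* In the last arrangement, form two arms by following $\lceil4r/(c_0m)\rceil$ blocks forward and backward from the start of a colliding block. Form a third arm in the same way from the other colliding block. If the collision is with another loop, instead follow that loop for $\lceil r/c_0\rceil$ steps.

The three arms use disjoint edges of $\Gamma$, and they start within distance $Cm$ of one another. By (5.7) and (5.5), their displacements have norm at least $r$. Choose two whose displacements $a,b$ satisfy (5.4), and modify the last surgery as follows:

- remove these two arms entirely, treating each maximal break-free run as one window;
- discard the joins of their blocks and of the breaks inside them;
- join the two starting points, and join the two far ends.

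Removing more edges preserves separation. There are still at most $J$ windows, joins and moved components, and windows and joins still have size at most $\ell$.

The windows in the two arms have total cost at least $\|a\|+\|b\|-C$. The two new joins have total distance at most $\|a-b\|+Cm$. Every other window pays for its own join, and each remaining break costs at most $1$. The gain is therefore at least $\kappa r-Cm\ge k$. ∎

## 6. Mixing on the torus

*Proof of Theorem 1.3.* Subtract a constant so that $\pi(f\mid\Gamma=\varnothing)=0$. For $\Gamma\ne\varnothing$, take the surgeries of Proposition 5.3. By Cauchy–Schwarz and Lemma 4.3,
$$\pi(f\mid\Gamma)^2=\langle f\rangle_{S_0}^2\le2\langle f^2\rangle_{S_n}+L^C\sum_{j=0}^n\langle\Psi\rangle_{S_j}.$$

Multiply by $\bar\pi(\Gamma)$ and sum over $\Gamma$. Apply (5.2) to the first term and (5.1) to the second. Together with (2.1) and Corollary 4.4, this gives
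$$\pi(f^2)\le\big(L^Ce^{-\tau k/2}+e^{C\ell-cs}\big)\pi(f^2)+e^{C\ell}\pi(\mathcal D).$$

The constants do not depend on the scales. Since $k/\log L$ and $s/\ell$ were chosen large, the coefficient of $\pi(f^2)$ on the right is at most $1/2$. Absorbing that term and applying Lemma 4.1, we get
$$\operatorname{Var}_\pi(f)\le\pi(f^2)\le e^{Cs}\mathcal E(f).$$
As $s=O(\log L)$, this proves the theorem for large $L$. The remaining values of $L$ are covered by irreducibility, after enlarging the exponent. ∎

## Appendix A. Proofs of the equilibrium inputs

### A.1 Two-point functions

*Pro of Lemma 3.2.* Part (1) consists of the Griffiths inequalities [FV, Chapter 3], which pass to infinite couplings by continuity.

The box bound in (2) follows from (1) and Theorem 3.1. For the general bound, choose a fixed ball for which the Simon inequality [S] is a strict contraction on $\mathbb Z^d$. This is possible by Theorem 3.1. The ball embeds in $\mathbb T$, so iterating gives exponential decay on $\mathbb T$, and hence on every $H$.

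For (3), fix $\varepsilon>0$. Choose $b$ so large that $G(0,w)\ge e^{-\tau\|w\|-\varepsilon b}$ whenever $\|w\|\le2b$. The same bound holds with $2\varepsilon b$ in a sufficiently large fixed box.

Connect $x$ to $y$ by at most $n/b+1$ steps of norm at most $2b$, through lattice points within distance $d$ of the straight segment. By Griffiths' inequality,
$$-\log G_Q(x,y)\le\tau\operatorname{dist}(x,y)+(n/b+1)(2d\tau+2\varepsilon b).$$
Let $n\to\infty$, then $b\to\infty$, then $\varepsilon\to0$. ∎

### A.2 Path weights

*Proof of Lemma 3.3.* Adding an edge $e=uv$ to $H$ multiplies $Z_H$ by $1+z^{|e|}G_H(u,v)$, which is increasing in $H$.

Let $Q$ be a box containing all the paths in the first sum and all edges incident to them. Deleting those incident edges one at a time gives
$$\frac{Z_{H-\eta}}{Z_H}\le\frac{Z_{(H\cap Q)-\eta}}{Z_{H\cap Q}} .$$
A path $\eta$ together with an even set that avoids it has boundary $\{x\}+\{y\}$, and this union determines both. So the first sum is at most $G_{H\cap Q}(x,y)Z_H$, and Lemma 3.2(2) applies.

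For the second sum, fix a large constant $b$. Follow $\eta$ until it first reaches distance $b$ from its start, skip one edge, and repeat. This splits $\eta$ into vertex-disjoint pieces, each with at most $Cb^d$ vertices.

The ratio $Z_{H-\eta}/Z_H$ telescopes over the pieces. Sum over them from last to first, using the first bound. The last piece, which may be incomplete, contributes at most $Cb^d$. Every other piece, with its skipped edge, contributes at most $Cb^de^{-\tau b}\le1/2$. There are at least $n/(Cb^d)-1$ such pieces. ∎

### A.3 Switching and decoupling

*Proof of Lemma 3.4.* For (1), fix the two ends $x,y$. Choose the path by a rule that depends only on $B+B'$, and add it to both $B$ and $B'$. This map is injective and preserves $|B|+|B'|$. It gives both sets the boundary $\{x,y\}$, and they still avoid $U$ and $U'$ respectively. So the probability is at most
$$G_{\widehat{\mathbb T}-U}(x,y)\,G_{\widehat{\mathbb T}-U'}(x,y).$$
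Sum over $x,y$ using Lemma 3.2(2).

For (2), compare pairs $(B,B')$ drawn from $\nu_{U\cup V}\otimes\nu_\varnothing$ with pairs drawn from $\nu_U\otimes\nu_V$. By (1), under either law, no loop of $B+B'$ meets both $U$ and $V$, except with probability $L^Ce^{-cn}$.

Outside this exceptional event, add to both sets all loops of $B+B'$ that meet $V$. This transfers every edge at $V$ from one set to the other and changes nothing at $U$. It is a weight-preserving bijection between the non-exceptional pairs of the two kinds, which proves (2). ∎
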